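\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\inpro}{\langle}{\rangle}
\DeclarePairedDelimiter{\ket}{\lvert}{\rangle}
\DeclarePairedDelimiter{\bra}{\langle}{\rvert}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[No local quantum analogue of Dinur's lemma]{Dinur's amplification lemma has no local quantum analogue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
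I. Dinur proved the PCP theorem by iterating a local transformation which doubles the gap of a constraint system. Finding such a transformation for local Hamiltonians is a long-standing approach to the quantum PCP conjecture. We show that none exists for Hamiltonians of bounded degree. A local reduction with light cones of size $C$ cannot in general multiply the normalized ground energy by more than $O(\log C)$, whereas the classical gain is a power of $C$. The reduction may use any number of copies of the witness, add and discard qubits, and have negligible completeness error.

We also show that two individual steps of Dinur's proof fail. Local degree reduction with polynomial light cones loses an almost linear factor in the degree. Local alphabet reduction from dimension $D$, using boundedly many copies, loses a factor $\Omega(\log^2D)$ however large its gadgets are.
\end{abstract}
\maketitle

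\section{Introduction}
The quantum PCP conjecture asserts that it is QMA-hard to approximate the ground energy per term of a local Hamiltonian within a constant \cite{AAV13}.
Dinur \cite{Din07} derived the classical PCP theorem from one lemma: a constraint system can be transformed into another of the same kind, with linear blow-up, so that satisfiability is preserved and a small unsatisfiability is doubled.
The transformation consists of degree reduction, powering and alphabet reduction.

Aharonov, Arad, Landau and Vazirani \cite{AALV09} began the program of quantizing this proof, and recorded the speculation that no-cloning makes it impossible.
Their amplification increases the number of qubits in a term, and so does that of Bergamaschi, Metger, Vidick and Zhang \cite{BMVZ25}.
Bafna, Nguyen and Zhang \cite{BNZ26} recently amplified the combinatorial gap by increasing the local dimension and the degree instead. They point out that no quantum version of proof composition is known.
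On the negative side, Arad \cite{Ara10} and Brand\~ao and Harrow \cite{BH13} placed certain approximation problems in NP, so that a direct analogue of parallel repetition would contradict the conjecture unless $\mathrm{QMA}=\mathrm{NP}$.
The result closest to ours is due to Aharonov and Zhou \cite{AZ18}. They ruled out degree reductions which reproduce the ground space and the spectral gap, and explained that this leaves open the reductions relevant to quantum PCPs, which only have to preserve the promise gap.

We prove unconditional impossibility results for the promise gap itself. We first fix the class of reductions.

\begin{defn}
\begin{itemize}
\item A \emph{Hamiltonian} $H$ is a list of $m(H)$ operators $0\leq h_e\leq1$, each with a specified nonempty set of sites on which it acts. We also write $H$ for their sum. The sites are qubits unless stated otherwise.
\item $H$ has \emph{type} $(q,d)$ if each term acts on at most $q$ qubits and each qubit occurs in at most $d$ terms. It is \emph{stoquastic} if all off-diagonal entries of its terms are nonpositive.
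\item $E_0(H)$ is the least eigenvalue of $H$, and $\lambda(H)\coloneqq E_0(H)/m(H)$.
\item A state $\rho$, possibly mixed, \emph{satisfies} $h_e$ if $\Tr(h_e\rho)=0$.
\end{itemize}
\end{defn}

\begin{defn}\label{def:local}
Let $H=(h_e)$ act on $n$ qubits. A Hamiltonian $H'=(h'_\alpha)$ is a \emph{$(C,k)$-local reduction} of $H$ \emph{with error $\ve$} if there is a channel $\cE$ from $k$ copies of the qubits of $H$ to the qubits of $H'$ with the following properties.
\begin{itemize}
\item \emph{Local witness map.} $\cE$ appends ancillas $\ket0$, for a total of at most $Ckn$ qubits, applies a unitary $U$, and discards some qubits. Conjugation $O\mapsto UOU^*$ sends the operators on any one qubit to operators on a set of at most $C$ qubits, its \emph{light cone}.
\item \emph{Local completeness.} Each $\alpha$ has a set $S_\alpha$ of at most $C$ terms of $H$, and each term of $H$ lies in at most $C$ of these sets, such that
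\begin{equation}\label{eq:complete}
\rho\text{ satisfies every term in }S_\alpha\quad\Longrightarrow\quad\Tr\bigl(h'_\alpha\,\cE(\rho^{\otimes k})\bigr)\leq\ve.
\end{equation}
\end{itemize}
The reduction is \emph{exact} if $\ve=0$.
\end{defn}

Neither $H'$ nor $\cE$ has to be efficiently computable or to respect the geometry of $H$, and nothing is required of the other low-energy states of $H'$.
Local completeness is automatic for gadget constructions. Suppose that, on a fixed layout, $h'_\alpha$ and the gates which influence it are determined by the terms in $S_\alpha$, and that zero-energy states are always mapped to zero-energy states. Replacing the terms outside $S_\alpha$ by $0$ then gives \eqref{eq:complete}.

On instances of bounded degree, Dinur's transformation is an exact $(O(1),1)$-local reduction: each new variable is computed from boundedly many old ones, and each new constraint follows from boundedly many old ones. Its iterates therefore have gain $C^{\Omega(1)}$. The quantum situation is exponentially worse.

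\begin{thmA}
For all $q,d$ there is a constant $c$ with the following property. For all $C\geq2$ and $k\geq1$ there are stoquastic Hamiltonians $H$ of type $(6,10)$, with $m=m(H)$ arbitrarily large and $m^{-6}\leq\lambda(H)\leq m^{-1}$, such that every $(C,k)$-local reduction $H'$ of $H$ of type $(q,d)$ and error $m^{-30}$ satisfies
\[\lambda(H')\leq c\log C\cdot\lambda(H).\]
\end{thmA}

The Hamiltonians are explicit, and $m=(Ck)^{O(1)}$ is enough. The bound does not depend on $k$.

\begin{thmA}
\begin{enumerate}
\item Let $\mathcal C$ be a class of Hamiltonians of a fixed type which contains the stoquastic ones of type $(6,10)$. There are no constants $C,k$ and $\lambda_0>0$ such that every $H\in\mathcal C$ has an exact $(C,k)$-local reduction $H'\in\mathcal C$ with $\lambda(H')\geq\min(2\lambda(H),\lambda_0)$.
\item For all $q,d,k$ and $C,\mu\geq2$ there is a Hamiltonian $H$ of type $(6,10\mu)$ with $\lambda(H)>0$ such that every $(C,k)$-local reduction $H'$ of type $(q,d)$ and error $m(H)^{-30}$ satisfies
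\[\lambda(H')\leq O_{q,d}\Bigl(\frac{\log(C\mu)}{\mu}\Bigr)\lambda(H).\]
\end{enumerate}
\end{thmA}

By comparison, classical degree reduction has $C=O(\mu)$ and loses only a constant factor.

Classical alphabet reduction uses gadgets which may be huge in terms of the alphabet, so we treat it without any bound on size or degree.

\begin{defn}
A \emph{chain} is a Hamiltonian $(h_0,\dots,h_n)$ on sites $1,\dots,n$, where $h_j$ acts within $\{j,j+1\}$. In a \emph{reduction of radius $r$ with $k$ copies}, the channel $\cE$ embeds the $k$ copies of each site isometrically into a register of arbitrarily many qubits, and then applies $r$ layers of unitaries on disjoint pairs of adjacent registers. The output $H'$ is a Hamiltonian on any of these qubits which satisfies \eqref{eq:complete}, each $S_\alpha$ consisting of at most $r$ consecutive terms.
\end{defn}

Dinur's composition with an assignment tester has $r=2$ and $k=1$, and its loss is independent of the alphabet.

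\begin{thmA}
For all $r\geq1$ and $D\geq2$ there is a chain $H$ with sites of dimension $D+2$ and $\lambda(H)\geq(7r)^{-3}$ with the following property. If $H'$ is a reduction of radius $r$ with $k$ copies and error $D^{-2}$, and its terms act on at most $q$ qubits, then
\[\lambda(H')\leq O_r\Bigl(\frac{q^2k^2}{\log^2D}\Bigr).\]
\end{thmA}

These theorems do not refute the quantum PCP conjecture. They leave open nonlocal reductions and lemmas which apply only to special Hamiltonians. Theorems A and B do not cover iterations in which the degree or the local dimension keeps growing, and Theorem C gives an unbounded loss only when $k=o(\log D)$.

\subsection*{Outline of the proofs}
For Theorem A we use a Feynman--Kitaev Hamiltonian \cite{KSV02} with a weighted clock, as in \cite{BC18}. An estimate of Lieb--Robinson type \cite{LR72} bounds the energy which one copy of the witness can contribute; finite speed of propagation also underlies \cite{AZ18}. A dimension count bounds the number of copies which contribute. It uses low-degree approximations to the projection onto a shallow-circuit state, a tool known from \cite{AN22}.

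Theorem B follows by composing reductions.

For Theorem C we regard a polynomial in $H'$ as a protocol with little communication, a viewpoint taken from \cite{AHS22}.

\subsection*{Notations}
We write $[n]=\{1,\dots,n\}$, and $\log$ is the natural logarithm. A \emph{Pauli string} is a tensor product of the matrices $1,X,Y,Z$, and its \emph{weight} is the number of factors other than $1$. Two terms \emph{overlap} if they share a qubit, and distances between terms are taken in the overlap graph. Operators are extended by the identity to any additional qubits.

\section{Proof of Theorem A}
We begin with an informal description. The Hamiltonian describes a clock which runs a circuit, walks down a binary tree, and is penalized at the leaves. Its history state can be cut off at the top of the tree or continued to a leaf. The two resulting states are very close, and each violates a single term. Since the tree has many leaves, for some leaf these two defects remain far apart after the reduction. This forces $E_0(H')$ to be at most about $kE_0(H)$.

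That estimate alone would allow a reduction to gain by keeping a small part of many copies. The circuit prevents this. It fetches one block from a large memory, and the witness decides which one. A copy can contribute only if the qubits of $H'$ have access to the fetched block. For a suitable choice of the block, this holds for only $O(m(H')/m(H))$ copies.

Throughout this section, $q,d,C,k$ are fixed and implied constants depend only on $q$ and $d$. We may assume that $\Delta\coloneqq qd\geq2$. Put
\[R\coloneqq\lceil6\log C\rceil,\qquad J\coloneqq6kC,\]
and let $\ell$ be the least integer with $2^\ell>C^2\Delta^R$. Thus $\ell=O(R)=O(\log C)$. Let $b$ be a large integer, and let $L$ be the least integer with
\[p\coloneqq4^{-L}\leq(Jb)^{-2}.\]
Every largeness assumption on $b$ made below holds once $b\geq(Ck)^{c'}$, for a constant $c'=c'(q,d)$.

\subsection{The Hamiltonian}
The \emph{data qubits} are
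\[x_{j,a}\ \ (j\in[J],\,a\in[b]),\quad y_{j,a}\ \ (0\leq j\leq J,\,a\in[b]),\quad s_{j,a}\ \ (j\in[J],\,0\leq a\leq b).\]
For $(j,a)\in[J]\times[b]$ in lexicographic order, the circuit applies three gates: it swaps $s_{j,a-1}$ with $s_{j,a}$, swaps $y_{j-1,a}$ with $y_{j,a}$, and then swaps $y_{j,a}$ with $x_{j,a}$ controlled on $s_{j,a}=1$. We call $s_{1,0},\dots,s_{J,0}$ the \emph{selectors}. If $s_{i,0}$ is the only selector equal to $1$, the circuit moves the content of the block $x_i\coloneqq(x_{i,a})_a$ to the register $y_J\coloneqq(y_{J,a})_a$.

Put
\[t_1\coloneqq L,\quad t_2\coloneqq t_1+3Jb,\quad t_3\coloneqq t_2+L,\quad t_4\coloneqq t_3+\ell+2.\]
Let $G_t$, $t_1<t\leq t_2$, be the gates of the circuit, and let $G_t=1$ at all other times. Let $w_t=\frac12$ if $1\leq t\leq t_1$ or $t_2<t\leq t_3$, and $w_t=1$ otherwise. Put $\pi_t\coloneqq w_1\cdots w_t$ and $\pi_0\coloneqq1$. Then $\pi_t^2=p$ on $[t_1,t_2]$ and $\pi_t^2=p^2$ on $[t_3,t_4]$.

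Take a rooted tree with levels $0,\dots,t_4$, in which the vertices on levels less than $t_3+2$ have one child and all other internal vertices have two. It has $2^\ell$ leaves. Each vertex carries a \emph{clock qubit}. Each vertex with two children also carries a \emph{switch qubit}, whose basis states point to the two children. For a vertex $v$ with parent $v^-$, let $\Sigma_v$ be the projection onto the state in which the switch of $v^-$ points to $v$, with $\Sigma_v=1$ if there is no switch. If $v$ is on level $t$, define a projection on the clock qubits $(v^-,v)$ and the data by
\[\Lambda_v\coloneqq\frac{w_t^2\ket{10}\bra{10}+\ket{11}\bra{11}-w_t\bigl(\ket{11}\bra{10}+\ket{10}\bra{11}\bigr)\otimes G_t}{1+w_t^2}.\]
The terms of $H$ are the following.
\begin{itemize}
\item $\ket0\bra0$ on the root, and $\ket{01}\bra{01}$ on each pair $(v^-,v)$.
\item The \emph{propagation terms} of a non-root vertex $v$: the terms $\Sigma_v\Sigma_{v'}\Lambda_v\ket0\bra0_{v'}$ for the children $v'$ of $v$, or the single term $\Sigma_v\Lambda_v$ if $v$ is a leaf.
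\item The \emph{leaf terms} $h_z\coloneqq\ket1\bra1_z$ for the leaves $z$.
\end{itemize}
They are stoquastic and act on at most six qubits. A clock qubit occurs in at most $3+(4+2+1)=10$ terms, a switch in at most six, and a data qubit in at most three. So $H$ has type $(6,10)$. Let $h_*$ be the unique propagation term on level $t_3+1$.

For use in Theorem B, let $H^{[\mu]}$, $1\leq\mu\leq C$, be obtained by listing $\mu$ times each leaf term and each propagation term on a level greater than $t_2$. With $m\coloneqq m(H)$, we have
\[6Jb\leq m\leq m(H^{[\mu]})\leq6Jb+O(C(L+2^\ell))\leq7Jb,\qquad p\geq m^{-2}.\]

For a leaf $z$, let $\ket t$ be the following basis state of the clocks and switches. The switches on the path to $z$ point along it, its clock qubits on levels $0,\dots,t$ are $1$, and all other clocks and switches are $0$. For any state $\psi$ of the data, possibly entangled with a reference system, consider the vector
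\begin{equation}\label{eq:history}
\sum_{t=0}^{s}\pi_t\ket t\otimes G_t\cdots G_1\psi.
\end{equation}
For $s=t_3$ it is annihilated by every term except $h_*$, and for $s=t_4$ by every term except $h_z$. Indeed, a propagation term which leaves the path vanishes because of a factor $\Sigma$ or because $v^-$ is $0$, while $\Lambda_v$ annihilates $\ket{10}\otimes\chi+w_t\ket{11}\otimes G_t\chi$ for every $\chi$. In particular, $\lambda(H)\leq1/m$.

\begin{lem}\label{lem:lower}
$E_0(H^{[\mu]})\geq\dfrac{\mu p^2}{4(\ell+5)}$ for $1\leq\mu\leq C$.
\end{lem}

\begin{proof}
All terms are diagonal in the switches, so we may fix their values. They select a path from the root to a leaf. Drop all terms which do not belong to this path. The span of the clock strings $1^{t+1}0^{t_4-t}$ on the path is invariant, and on its orthogonal complement the terms of the first kind give energy at least $1$.

Write a vector in the span as $\sum_t\pi_t\ket t\otimes G_t\cdots G_1g_t$. Its energy is
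\[\mathcal Q=\sum_{t=1}^{t_4}\frac{\mu_t\norm{g_t-g_{t-1}}^2}{\pi_t^{-2}+\pi_{t-1}^{-2}}+\mu\pi_{t_4}^2\norm{g_{t_4}}^2,\]
where $\mu_t=1$ for $t\leq t_2$ and $\mu_t=\mu$ otherwise. Express $g_s$ as a telescoping sum ending in $g_{t_4}$. The Cauchy--Schwarz inequality gives
\[\norm{g_s}^2\leq2\mathcal Q\Bigl(\sum_{t\leq t_2}\pi_t^{-2}+\frac1\mu\sum_{t\geq t_2}\pi_t^{-2}\Bigr)
\leq2\mathcal Q\Bigl(\frac{3Jb+2}{p}+\frac{\ell+4}{\mu p^2}\Bigr)\leq\frac{2(\ell+5)}{\mu p^2}\mathcal Q\]
for every $s$. Since $\sum_s\pi_s^2\leq2$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:upper}
Every $(C,k)$-local reduction $H'$ of $H$ of type $(q,d)$ and error $m^{-30}$ satisfies $\lambda(H')=O(p^2/m)$.
\end{prop}

\begin{proof}[Proof of Theorem A from Proposition \ref{prop:upper}]
Lemma \ref{lem:lower} gives $\lambda(H)\geq p^2/(4(\ell+5)m)\geq m^{-6}$. Hence $\lambda(H')/\lambda(H)=O(\ell)=O(\log C)$.
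\end{proof}

The next two subsections provide the two estimates needed for the proposition.

\subsection{Two distant defects}
In the following lemma, the main term of the bound carries no factor $\abs A$ or $\abs B$. This is what makes the gain logarithmic.

\begin{lem}\label{lem:defects}
Let $H'$ have $m'$ terms, each of which overlaps at most $\Delta$ terms, including itself. Let $A,B$ be sets of terms at distance greater than $R$, with $\abs A,\abs B\leq e^{R/6}$. Let $u,v$ be unit vectors with
\[\norm{h'_\alpha u}\leq\beta\quad(\alpha\notin A),\qquad\norm{h'_\alpha v}\leq\beta\quad(\alpha\notin B).\]
If $\sigma\coloneqq\norm{u-v}^2+5(Rm')^3\beta\leq\frac12$, then $E_0(H')\leq15\Delta\sigma/R$.
\end{lem}

\begin{proof}
Put $\delta\coloneqq\norm{u-v}$, $\tau\coloneqq R/(e^2\Delta)$ and $f(s)\coloneqq\inpro{u,e^{-sH'}v}$. Then $\operatorname{Re}f(0)=1-\delta^2/2$, and $\abs{f'(0)}\leq m'\beta$ because $A\cap B=\emptyset$. For $0\leq s\leq\tau$ we estimate
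\[f''(s)=\sum_{\alpha,\gamma}\inpro{u,h'_\alpha e^{-sH'}h'_\gamma v}.\]
A summand with $\alpha\notin A$ or $\gamma\notin B$ has modulus at most $\beta$. So let $\alpha\in A$ and $\gamma\in B$. The exponential series gives
\[e^{-sH'}=\IE\bigl[(1-h'_{\alpha_1})\cdots(1-h'_{\alpha_n})\bigr],\]
where $n$ is Poisson with mean $sm'$ and the $\alpha_j$ are independent and uniform. Consider the product
\[\Omega\coloneqq h'_\alpha(1-h'_{\alpha_1})\cdots(1-h'_{\alpha_n})h'_\gamma.\]
Going from left to right, call a factor \emph{active} if its index is in $A$ or if it overlaps an earlier active factor. An inactive factor commutes with all earlier active ones, so the inactive factors can be moved to the left of the active ones.

If no active factor has its index in $B$, the product of the active factors maps $v$ to within $n\beta$ of $h'_\alpha v$. In this case $\norm{\Omega v}\leq(n+1)\beta$.

Otherwise $\Omega$ contains a subsequence of consecutively overlapping factors which starts in $A$ and ends in $B$. It has at least $R+2$ members. Hence $(\alpha_1,\dots,\alpha_n)$ contains, as a subsequence, one of at most $\abs A\Delta^R$ fixed words of length $R$. Each such word occurs $s^R/R!$ times in expectation, so this case has probability at most
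\[\abs A\frac{(s\Delta)^R}{R!}\leq\abs Ae^{-R}.\]
Here we use $\norm{h'_\alpha u},\norm{h'_\gamma v}\leq\delta+\beta$, which gives $\abs{\inpro{u,\Omega v}}\leq\delta^2+5\beta$.

Summing over $\alpha$ and $\gamma$, we obtain
\[\abs{f''(s)}\leq\abs A^2\abs Be^{-R}\delta^2+m'^2(sm'+6)\beta\leq e^{-R/2}\delta^2+7Rm'^3\beta.\]
Since $\tau\leq R$ and $\tau^2e^{-R/2}\leq1$, Taylor's formula yields
\[e^{-\tau E_0(H')}\geq\operatorname{Re}f(\tau)\geq1-\sigma\geq e^{-2\sigma}.\]
It remains to note that $2e^2<15$.
\end{proof}

\subsection{Accessible blocks}
We recall a standard property of Chebyshev polynomials, which is also used for Theorem C.

\begin{lem}\label{lem:cheb}
For $0<\lambda\leq1$ and an integer $\kappa\geq1$, there is a polynomial $g$ of degree $\kappa$ such that $g(0)=1$, $\abs g\leq2e^{-2\kappa\sqrt\lambda}$ on $[\lambda,1]$, and the moduli of the coefficients of $g$ sum to at most $6^\kappa$.
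\end{lem}

\begin{proof}
Let $T_\kappa$ be the Chebyshev polynomial and let $\zeta_j\in(0,1)$ be the zeros of $T_\kappa(1-2\zeta)$. Put $g(\zeta)\coloneqq\prod_j\bigl(1-\zeta/(\lambda+(1-\lambda)\zeta_j)\bigr)$. The coefficient sum is $g(-1)\leq\prod_j(1+1/\zeta_j)=T_\kappa(3)\leq6^\kappa$. If $\lambda=1$, then $g(1)=0$. Otherwise
\[g(\zeta)=T_\kappa\Bigl(\frac{1+\lambda-2\zeta}{1-\lambda}\Bigr)\Big/T_\kappa\Bigl(\frac{1+\lambda}{1-\lambda}\Bigr),\]
and the denominator is at least $\frac12\bigl(\frac{1+\sqrt\lambda}{1-\sqrt\lambda}\bigr)^\kappa\geq\frac12e^{2\kappa\sqrt\lambda}$.
\end{proof}

Consider $N$ qubits in a product of EPR pairs and basis states. Call one qubit of each pair a \emph{reference qubit}. Let $\xi$ be the result of applying to the other qubits a unitary $U$ with light cones of size at most $C$. Fix a set $T$ of non-reference qubits and $0<\eta\leq\frac14$.

\begin{defn}
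A set $F$ of $b$ reference qubits is \emph{accessible} if, for at least $\eta4^b$ Pauli strings $P$ on $F$, there is a contraction $M$ acting on $T$ with $\abs{\inpro{\xi,PM\xi}}\geq\eta$.
\end{defn}

For a general state, $T$ could hold one block chosen at random, and then about $1/\eta$ blocks would be accessible with $\abs T\approx b$. Small light cones exclude this.

\begin{lem}\label{lem:capacity}
If $F_1,\dots,F_\nu$ are disjoint and accessible, then
\[\nu b\leq\abs T+O\bigl(\nu^2C\sqrt N\log N\log(1/\eta)\bigr).\]
\end{lem}

\begin{proof}
Assume $\nu\geq1$. For each factor of the initial product state, conjugate the projection onto its orthogonal complement by $U$. We get at most $N$ commuting projections, each acting on at most $C+1$ qubits, whose sum $K$ has kernel $\IC\xi$. Take $g$ from Lemma \ref{lem:cheb} with $\lambda=1/N$ and $\kappa=\lceil\nu\sqrt N\log(1/\eta)\rceil$. Then $\Gamma\coloneqq g(K/N)$ is a contraction with
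\[\norm[\big]{\Gamma-\ket\xi\bra\xi}\leq2\eta^{2\nu},\]
and it is a linear combination of Pauli strings of weight at most $(C+1)\kappa$.

Let $\cW$ be the span of the vectors $P\xi$, where $P$ is a Pauli string of weight at most $\nu(C+1)\kappa$ outside $T$. Then
\[\dim\cW\leq4^{\abs T}(4N)^{\nu(C+1)\kappa}.\]
For each $j$, choose a string $P_j$ on $F_j$ and a contraction $M_j$ on $T$ such that $c_j\coloneqq\inpro{\xi,P_jM_j\xi}$ has modulus at least $\eta$. Put
\[\chi\coloneqq(\Gamma P_\nu M_\nu)\cdots(\Gamma P_1M_1)\xi.\]
Replacing the factors $\Gamma$ by $\ket\xi\bra\xi$ one at a time gives
\[\norm{\chi-c_1\cdots c_\nu\xi}\leq2\nu\eta^{2\nu}\leq\tfrac12\abs{c_1\cdots c_\nu}.\]
The $P_j$ are involutions which commute with each other and with all $M_j$. Therefore $P_1\cdots P_\nu\chi=\Gamma_\nu M_\nu\cdots\Gamma_1M_1\xi$, where each $\Gamma_j$ is a conjugate of $\Gamma$ by a Pauli string. This vector lies in $\cW$. Hence $P_1\cdots P_\nu\xi$ is within distance $\frac12$ of $\cW$.

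The reference qubits are maximally mixed in $\xi$, so different choices of $(P_1,\dots,P_\nu)$ give orthonormal vectors. It follows that $\dim\cW\geq\frac34(\eta4^b)^\nu$. Compare the two bounds on $\dim\cW$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}
Let $U$ and $S_\alpha$ be as in Definition \ref{def:local}, and put $m'\coloneqq m(H')$. We keep the discarded qubits as part of the system; no term of $H'$ acts on them.

\emph{Step 1: the leaf.}
Put $A\coloneqq\{\alpha:h_*\in S_\alpha\}$, so that $\abs A\leq C\leq e^{R/6}$. At most $C\Delta^R$ terms are within distance $R$ of $A$, and their sets $S_\alpha$ contain at most $C^2\Delta^R<2^\ell$ leaf terms. Fix a leaf $z$ whose term is not among them. Then $B\coloneqq\{\alpha:h_z\in S_\alpha\}$ has at most $C$ elements and is at distance greater than $R$ from $A$.

\emph{Step 2: the block.}
For $c\in[k]$ and $j\in[J]$, introduce a set $F_{c,j}$ of $b$ reference qubits forming EPR pairs with the block $x_j$ of the $c$-th copy. In each copy, set all other data qubits to $0$ and put the clocks and switches in the state $\ket{t=0}$ for the leaf $z$. Append the ancillas and apply $U$. Call the result $\xi$. It has $N=O(CkJb)$ qubits.

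Let $T$ consist of the qubits on which some term of $H'$ acts, together with the light cones of the following qubits in all copies: the selectors, the register $y_J$, and the clock qubits on levels $1,\dots,t_1$. Then
\[\abs T\leq qm'+kC(J+b+L)\leq qm'+2kCb.\]
Apply Lemma \ref{lem:capacity} with $\eta\coloneqq m^{-5}$ to the accessible sets among the $F_{c,j}$. There are at most $kJ$ of them, so the error term is $(Ck)^{O(1)}\sqrt b\log^2b\leq b$. Hence their number is at most $qm'/b+3kC=qm'/b+J/2$. Choose $i\in[J]$ such that
\[I\coloneqq\{c\in[k]:F_{c,i}\text{ is accessible}\}\]
has at most $qm'/(Jb)+\frac12$ elements. Since $\abs I$ is an integer,
\begin{equation}\label{eq:few}
\abs I\leq\frac{2qm'}{Jb}=O\Bigl(\frac{m'}m\Bigr).
\end{equation}

Let $\Pi_c$ be the conjugate by $U$ of the projection onto $b$ EPR pairs between $F_{c,i}$ and the register $y_J$ of the $c$-th copy. It has the form $4^{-b}\sum_P\pm P\tilde P$, where $P$ runs over the Pauli strings on $F_{c,i}$ and each $\tilde P$ is a unitary on $T$. Thus, for $c\notin I$ and every unitary $M$ on $T$,
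\begin{equation}\label{eq:nofetch}
\norm{\Pi_cM\xi}^2\leq4^{-b}\sum_P\abs{\inpro{\xi,PM^*\tilde PM\xi}}\leq2\eta.
\end{equation}

\emph{Step 3: the history states.}
Let $\psi$ be the state of the data and references of one copy from Step 2, with the selector $s_{i,0}$ changed to $1$. Let $\phi_s$ be the vector \eqref{eq:history}, divided by $(\sum_{t\leq t_1}\pi_t^2)^{1/2}\geq1$. Put $\Phi_s\coloneqq U(\phi_s^{\otimes k}\otimes\ket{0\cdots0})$. No gate is applied up to time $t_1$, so the unit vector $\Phi_{t_1}$ is obtained from $\xi$ by a unitary on $T$. Since $\norm{\phi_{t_4}}^2\leq1+4Jbp\leq1+4/(Jb)$, we have
\begin{equation}\label{eq:near}
\norm{\Phi_s-\Phi_{t_1}}^2=\norm{\Phi_s}^2-1\leq\tfrac1{100}\qquad(s=t_3,t_4).
\end{equation}
Write $\Phi_{t_4}-\Phi_{t_3}=\sum_c\delta_c$, where
\[\delta_c\coloneqq U\bigl(\phi_{t_3}^{\otimes(c-1)}\otimes(\phi_{t_4}-\phi_{t_3})\otimes\phi_{t_4}^{\otimes(k-c)}\otimes\ket{0\cdots0}\bigr).\]
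These vectors are mutually orthogonal, and $\norm{\delta_c}^2\leq\theta\coloneqq2(\ell+2)p^2$. In $\delta_c$ the $c$-th copy has completed the circuit, so $\Pi_c\delta_c=\delta_c$.

\emph{Step 4: removing the copies outside $I$.}
Put $\delta'\coloneqq\sum_{c\notin I}\delta_c$. By \eqref{eq:nofetch}, every unitary $M$ on $T$ satisfies
\[\abs{\inpro{M\Phi_{t_1},\delta'}}\leq\sqrt{2\eta}\sum_{c\notin I}\norm{\delta_c}\leq\sqrt{2k\eta}\,\norm{\delta'}\leq m^{-2}\norm{\delta'}.\]
Suppose that $\delta'\neq0$. By Uhlmann's theorem, the reduced states of $\Phi_{t_1}$ and $\delta'/\norm{\delta'}$ on the complement of $T$ have fidelity at most $m^{-2}$. Their trace distance is therefore at least $1-m^{-2}$ \cite[Section 9.2]{NC00}. So there is a projection $Q$ acting on the complement of $T$ with
\[\norm{Q\Phi_{t_1}}^2\geq1-m^{-2},\qquad\norm{Q\delta'}^2\leq m^{-2}\norm{\delta'}^2\leq\theta/m.\]
If $\delta'=0$, take $Q=1$.

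By \eqref{eq:near}, the vectors $Q\Phi_{t_3}$ and $Q\Phi_{t_4}$ have norm at least $\frac45$. Let $u$ and $v$ be their respective normalizations. Using \eqref{eq:few}, we get
\[\norm{u-v}^2=O\Bigl(\norm[\Big]{\sum_{c\in I}\delta_c}^2+\norm{Q\delta'}^2\Bigr)=O\Bigl(\theta\abs I+\frac\theta m\Bigr)=O\Bigl(\frac{\ell p^2m'}{m}\Bigr).\]

\emph{Step 5: the energy.}
After normalizing and tracing out the references, $\phi_{t_3}$ satisfies every term of $H$ except $h_*$, and $\phi_{t_4}$ every term except $h_z$. The projection $Q$ commutes with all terms of $H'$. Hence \eqref{eq:complete} gives $\norm{h'_\alpha u}\leq\beta$ for $\alpha\notin A$ and $\norm{h'_\alpha v}\leq\beta$ for $\alpha\notin B$, with $\beta\coloneqq2m^{-15}$.

Since $m'\leq dN$, we have $Rm'\leq m^2$ and $5(Rm')^3\beta\leq10m^{-9}\leq p^2/m$. Thus Lemma \ref{lem:defects} applies with $\sigma=O(\ell p^2m'/m)$, which is less than $\frac12$ for large $b$. As $\ell=O(R)$, we conclude that $E_0(H')=O(p^2m'/m)$. \qed

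\section{Proof of Theorem B}

\begin{lem}\label{lem:compose}
Let $H'$ be an exact $(C,k)$-local reduction of $H$, and let $H''$ be a $(C',k')$-local reduction of $H'$ with error $\ve$. Then $H''$ is a $(CC',kk')$-local reduction of $H$ with error $\ve$.
\end{lem}

\begin{proof}
Use the channel $\cE'\circ\cE^{\otimes k'}$, postponing all discarding to the end. The sizes of the light cones multiply. If $H$ and $H'$ have $n$ and $n'$ qubits, the total number of qubits is at most $k'(Ckn-n')+C'k'n'\leq CC'kk'n$. To a term $\gamma$ of $H''$, assign the union of the sets $S_\alpha$ over $\alpha\in S'_\gamma$. If $\rho$ satisfies this union, then $\cE(\rho^{\otimes k})$ satisfies $S'_\gamma$, and \eqref{eq:complete} follows. Each union has at most $CC'$ elements, and each term of $H$ lies in at most $CC'$ of them.
\end{proof}

\subsection{Amplification}
Suppose that such constants exist; we may assume $C\geq2$. By Lemma \ref{lem:compose}, every $H\in\mathcal C$ has, for every $j$, an exact $(C^j,k^j)$-local reduction $H_j\in\mathcal C$ with
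\[\lambda(H_j)\geq\min(2^j\lambda(H),\lambda_0).\]
Let $c$ be the constant of Theorem A for the type of $\mathcal C$, and choose $j$ with $2^j>cj\log C$. Take $H$ from Theorem A for the parameters $(C^j,k^j)$, with $m(H)\geq2^j/\lambda_0$. Then $\lambda(H)>0$ and
\[2^j\lambda(H)\leq\lambda(H_j)\leq cj\log C\cdot\lambda(H),\]
a contradiction. This proves (1).

\subsection{Degree reduction}
Let $H$ be the Hamiltonian of Section 2 for the parameters $(C\mu,k)$. The Hamiltonian $H^{[\mu]}$ has type $(6,10\mu)$ and is an exact $(\mu,1)$-local reduction of $H$, with the identity channel. Let $H'$ be a $(C,k)$-local reduction of $H^{[\mu]}$ of type $(q,d)$ and error $m(H^{[\mu]})^{-30}\leq m^{-30}$. By Lemma \ref{lem:compose} and Proposition \ref{prop:upper}, $\lambda(H')=O_{q,d}(p^2/m)$. On the other hand, $m(H^{[\mu]})\leq2m$, so Lemma \ref{lem:lower} gives
\[\lambda(H^{[\mu]})\geq\frac{\mu p^2}{8(\ell+5)m},\qquad\ell=O_{q,d}(\log(C\mu)).\]
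Thus $H^{[\mu]}$ has the property in (2). \qed

\section{Proof of Theorem C}
Here the clock carries a $D$-dimensional system along the chain. An operator on much fewer than $\log D$ qubits cannot bring this system back to its starting point.

\subsection{The chain}
Put $n\coloneqq3r+1$. Each site has the basis $\{\circ,\bullet\}\cup[D]$. Let $h_0\coloneqq\ket\circ\bra\circ$ on site $1$ and $h_n\coloneqq1-\ket\circ\bra\circ$ on site $n$. For $1\leq j<n$, let $h_j$ be the projection on sites $j,j+1$ whose kernel is spanned by
\[\ket{{\circ}{\circ}},\qquad\ket{{\bullet}{\bullet}},\qquad\ket{x{\circ}}+\ket{{\bullet}x}\quad(x\in[D]).\]
The span of the vectors $\ket{t,x}\coloneqq\ket{\bullet^{t-1}\,x\,\circ^{n-t}}$ is invariant under $H$. Every other basis string is penalized by $h_0$ or $h_n$, or contains an adjacent pair orthogonal to the kernel above. So $H\geq1$ on the complement of this span. On the span, a vector $(f_t)_{t\in[n]}$ with $f_t\in\IC^D$ has energy
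\[\frac12\sum_{t<n}\norm{f_t-f_{t+1}}^2+\norm{f_n}^2\geq\frac1{2n}\max_t\norm{f_t}^2.\]
Hence $\lambda(H)\geq1/(2n^2(n+1))\geq(7r)^{-3}$.

With a reference system $F=\IC^D$, put
\[\phi_s\coloneqq D^{-1/2}\sum_{t\leq s}\sum_{x\in[D]}\ket{t,x}\otimes\ket x_F\qquad(s\in[n]).\]
This vector has norm $\sqrt s$ and is annihilated by every term except $h_s$.

\subsection{The upper bound}
Let $V$ be the isometry of the reduction, let $F_c$ be the reference of the $c$-th copy, and put
\[u\coloneqq V\phi_1^{\otimes k},\qquad v\coloneqq V\phi_n^{\otimes k},\qquad v'\coloneqq V\phi_{2r+1}^{\otimes k}.\]
Then $\norm u=\inpro{u,v}=1$ and $\norm v=n^{k/2}$. Moreover, $v-v'=\sum_cv_c$, where
\[v_c\coloneqq V\bigl(\phi_{2r+1}^{\otimes(c-1)}\otimes(\phi_n-\phi_{2r+1})\otimes\phi_n^{\otimes(k-c)}\bigr).\]

\begin{lem}\label{lem:signal}
If $M$ is a contraction acting on at most $j$ output qubits, then $\abs{\inpro{u,Mv_c}}\leq2^j\norm v/D$.
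\end{lem}

\begin{proof}
Let $Y$ be the union of the first $r+1$ registers. In $\phi_1$, the first site is maximally entangled with the reference. Push the corresponding projection for the $c$-th copy through the isometry of the first site and the $r$ layers. This gives a projection $\Pi$ on $Y\cup F_c$ with $\Pi u=u$ and $\Tr_{F_c}\Pi\leq1/D$.

The state of $Y\cup F_c$ depends only on the input state of $F_c$ and the first $2r+1$ sites. In $\phi_n-\phi_{2r+1}$ these sites are all $\bullet$. Hence the reduced state of $v_c/\norm{v_c}$ on $Y\cup F_c$ has the form $\rho_Y\otimes1/D$. This remains true after any Pauli string $P$ is applied to the output qubits. Therefore
\[\abs{\inpro{u,Pv_c}}\leq\norm{\Pi Pv_c}\leq\norm{v_c}/D\leq\norm v/D.\]
Finally, the Pauli coefficients of $M$ have $\ell_2$-norm at most $1$, and hence $\ell_1$-norm at most $2^j$.
\end{proof}

\begin{proof}[Proof of Theorem C]
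We may assume that $\lambda\coloneqq\lambda(H')>0$. The operator $K\coloneqq H'/m(H')$ has spectrum in $[\lambda,1]$. Write $K=K_0+K_1$, where $K_1$ collects the terms with $h_n\in S_\alpha$. For these terms $h_{2r+1}\notin S_\alpha$. Thus \eqref{eq:complete} gives
\[\norm{Kv-K_1(v-v')}=\norm{K_0v+K_1v'}\leq\norm v/D.\]
For $j\geq1$, the operator $K^{j-1}K_1$ is a convex combination of contractions, each acting on at most $qj$ qubits. By Lemma \ref{lem:signal},
\[\abs{\inpro{u,K^jv}}\leq(k+1)2^{qj}n^{k/2}/D\qquad(j\geq1).\]

Put $\kappa\coloneqq\lfloor\log_2D/(2q+6)\rfloor$, so that $6^\kappa2^{q\kappa}\leq\sqrt D$. If $\kappa=0$ or $2(k+1)n^{k/2}>\sqrt D$, then $\log D=O_r(qk)$ and the theorem follows from $\lambda\leq1$. Otherwise, take $g$ from Lemma \ref{lem:cheb}. Expanding $g$ in monomials, we obtain
\[\frac12\leq1-\frac{(k+1)n^{k/2}}{\sqrt D}\leq\abs{\inpro{u,g(K)v}}\leq2e^{-2\kappa\sqrt\lambda}\,n^{k/2}.\]
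Therefore $\sqrt\lambda\leq\log(4n^{k/2})/(2\kappa)=O_r(qk/\log D)$.
\end{proof}

\end{document}
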